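\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand\Z{{\bf Z}}
\newcommand\Q{{\bf Q}}
\newcommand\R{{\bf R}}
\newcommand\C{{\bf C}}
\renewcommand\P{{\bf P}}
\newcommand\Sp{{\rm Sp}}
\newcommand\Sym{{\rm Sym}}
\newcommand\Hom{{\rm Hom}}
\newcommand\Aut{{\rm Aut}}
\newcommand\im{{\rm im}\,}
\newcommand\fr{\mathfrak}
\newcommand\calL{{\mathcal L}}
\newcommand\Cb{\overline C}

\begin{document}

\title[Arithmetic monodromy for Calabi--Yau threefolds]
{Arithmetic monodromy for Calabi--Yau threefolds with a large complex structure limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete family of Calabi--Yau threefolds with a large complex structure
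limit point has arithmetic monodromy whenever $h^{2,1}\ge 4$ and $h^{2,1}\ne 9$. This
answers a question of Griffiths and Schmid for these families, and contrasts with the thin
monodromy of the mirror quintic. For $h^{2,1}=2,3,9$, the same conclusion holds unless the
cubic form of the limit point is of an explicit special type. The proof rests on the
geometry of the index cone of this cubic form.

\medskip\noindent
{\bf Keywords} Monodromy, thin groups, large complex structure limit points, cubic forms,
index cone

\medskip\noindent
{\bf Mathematics Subject Classification (2020)} Primary 14J32, Secondary 14D07, 22E40
\end{abstract}

\maketitle

\section*{Introduction}

The purpose of this paper is to determine the size of the monodromy group of a family of
Calabi--Yau threefolds from the cubic form attached to a large complex structure limit
point. Consider a complete algebraic family, over a base of dimension $r=h^{2,1}$. Its
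monodromy on $H^3$ is a subgroup $\Gamma\subset\Sp(2r+2,\Z)$. This is called
\emph{arithmetic} if it has finite index in the group of integral points of its Zariski
closure, and \emph{thin} otherwise.

Griffiths and Schmid \cite{GS} asked whether the monodromy groups of algebraic families are
arithmetic. This is so for the universal families of hypersurfaces and complete
intersections in projective space \cite{Beau}, where in odd dimensions one can apply
Janssen's theory of vanishing lattices \cite{Jan}. It is false in general \cite{DM, Nori},
and it is usually hard to decide for a given family; see \cite{Sarnak}.

For Calabi--Yau threefolds, most attention has gone to the case $r=1$. Brav and Thomas
\cite{BT} showed that seven of the fourteen hypergeometric groups are thin, including that
of the mirror quintic, whilst the other seven are arithmetic \cite{SV, Singh}. Further
examples of both kinds are found in \cite{Filip, CSSS}. For larger $r$ one has results on
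the Zariski closure, which is either symplectic or of Hermitian type
\cite{GSSZ, FL, Cec}, but these leave open the possibility of a thin group. The
arithmeticity results just mentioned start from explicit matrices or vanishing cycles, and
we know of none which follows from the existence of a large complex structure limit alone.

We show in Theorem \ref{main} that \emph{if the family has a large complex structure limit
point, and $r\ge4$, $r\ne9$, then $\Gamma$ is arithmetic.} More precisely, either $\Gamma$
has finite index in $\Sp(2r+2,\Z)$, or the period map is a dominant map to a Shimura
variety. The hypothesis on the limit point is the one under which mirror symmetry is
formulated \cite{Mor}, and nothing is assumed about the other degenerations. The conclusion
also holds for $r=2,3,9$, unless the cubic form $f$ of the limit point respectively has a
rational linear factor, is a product of three real linear forms, or is a form of the
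$3\times3$ determinant with no non-trivial rational zero. We do not decide these three
cases.

The idea is that, when $\Gamma$ is thin, the local monodromy cones fill out a whole
component of the index cone of $f$. This cone occurs in the study of K\"ahler moduli
\cite{Wil2, TW}. As in Section 3 of \cite{TW}, a face on which the Hessian of $f$ vanishes
but $f$ does not will split a cube off $f$. The gluing of monodromy cones was studied in
examples by Hosono and Takagi \cite{HT}. Our covering of the index cone is of the kind
considered by Looijenga \cite{Loo}, and its local finiteness away from $f=0$ is an analogue
of Wilson's theorem on the K\"ahler cone \cite{Wil1}. The link between extension data and
normal bundles of boundary divisors, used in the last step, is an idea of Green, Griffiths
and Robles \cite{GGR}.

In Section 1, we recall the structure of a large complex structure limit, and show that one
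additional unipotent element there forces arithmeticity. In Section 2, we classify the cubic
forms whose index cone has a suitable polyhedral covering; for $r\ge3$ they are norms of
Jordan algebras. In Section 3, we construct the covering from a thin monodromy group, and
then deal with the Jordan norms by a vanishing theorem on the boundary.

\section{Unipotent monodromy at large complex structure limits}

Only Hodge theory will be used. We therefore consider any polarized integral variation of
Hodge structure of weight 3, with Hodge numbers $(1,r,r,1)$, over a smooth connected
quasi-projective variety $S$ of dimension $r$. Let $V$ be a fibre of the rational local
system, with lattice $V_\Z$ and symplectic form $Q$. Let $\Gamma\subset\Sp(V_\Z)$ be the
monodromy group, $G$ the identity component of its Zariski closure, and $\fr g$ the Lie
algebra of $G$. We identify $\fr{sp}(V)$ with $\Sym^2V$. The group $G$ is semisimple,
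$\fr g$ is a subvariation of $\fr{sp}(V)$, and the lifted period map takes values in an
orbit of $G(\R)$ (\cite{GGK}, Chapter III).

Let $\overline S$ be a smooth compactification with normal crossing boundary $D$. At a point
of $D$ with unipotent local monodromy, the logarithms $N_i$ of the monodromies about the
branches of $D$ generate the \emph{monodromy cone}, which is defined up to conjugation by
$\Gamma$. We use the following facts from \cite{Sch, CK, CKS}. The Hodge filtration is
locally $\exp(\sum N_i\log z_i/2\pi i)\Psi$, with $\Psi$ holomorphic across $D$. All
strictly positive combinations of the $N_i$ have the same weight filtration, which each
$N_i$ lowers by 2, and they polarize the limit mixed Hodge structure defined by $\Psi$. The
weight filtration of $N_i+N_j$ is that of $N_j$ relative to that of $N_i$.

Following Morrison \cite{Mor}, but omitting his integrality condition, we call such a point
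a \emph{large complex structure limit point} if $r$ branches meet there, the weight
filtration $W$ satisfies
$$\dim W_0=\dim W_1=1,\qquad \dim W_2=r+1,$$
and $N_1,\ldots,N_r$ induce a basis of $\Hom(W_2/W_0,W_0)$. We assume throughout that such a
point exists. Its limit mixed Hodge structure is then Hodge--Tate, and the period map is
generically an immersion.

Replacing $S$ by a generically finite cover changes $\Gamma$ by finite index, and preserves
our assumption. To see the latter, take a monomial valuation at the limit point with
rationally independent weights, and extend it to the cover. At its centre on a normal
crossing compactification dominating $\overline S$ there are $r$ branches, whose logarithms
are independent non-negative combinations of the $N_i$. We may thus assume that
$\overline S$ is projective, that $D$ has simple normal crossings, that $\Gamma\subset G$,
and that $\Gamma$ is trivial modulo 3. Then $\Gamma$ is \emph{neat}; in particular, an
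eigenvalue of an element of $\Gamma$ which is a root of unity equals 1, and all local
monodromy is unipotent. The variation extends over components of $D$ with trivial monodromy,
and we absorb these into $S$.

Let $A$ be the rational span of $N_1,\ldots,N_r$. Let $\varepsilon$ generate
$W_0\cap V_\Z$, and put $E=\pm\varepsilon^2\in\fr{sp}(V)$. The \emph{cubic form} $f$ on $A$
is defined by
$$NN'N''=f(N,N',N'')\,E,\qquad f(N)=f(N,N,N),$$
with the sign chosen so that $f>0$ inside the monodromy cone. Under mirror symmetry it
corresponds to the cup-product form. For $y\in A_\R$, we write $M_y$ for the bilinear form
$f(y,\cdot,\cdot)$, and $H(y)=\det M_y$ for the Hessian determinant. Since $A$ is identified
with ${\rm Gr}^W_4$, the element $y$ has weight filtration $W$ if and only if
$f(y)H(y)\ne0$. By the Hodge--Riemann relations, $M_y$ has signature $(1,r-1)$ inside the
monodromy cone. Finally, let $\fr w=W_{-2}\,\fr{sp}(V)$, the Lie algebra of the group acting
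trivially on ${\rm Gr}^W$.

\begin{lem}\label{comm}
The centralizer of $A$ in $\fr w$ is $A\oplus\Q E$. Any subspace $\fr u$ with
$A\subsetneq\fr u\subset\fr w$ and $[A,\fr u]\subset\fr u$ contains $E$.

\begin{proof}
The subspace $W_2$ is Lagrangian, and restriction to it shows that
$\fr w=A\oplus\Sym^2W_2$. Complete $\varepsilon$ to a basis $\varepsilon,w_1,\ldots,w_r$ of
$W_2$ with $N_iw_j=\delta_{ij}\varepsilon$. On quadratic polynomials in these vectors,
${\rm ad}\,N_i$ acts as $\varepsilon\,\partial/\partial w_i$. Both claims follow.
\end{proof}
\end{lem}

The next dichotomy is essentially known (compare \cite{FL, Cec}).

\begin{lem}\label{dich}
Either $G=\Sp(V)$, or $\fr g\cap\fr w=A$. In the second case, the period map is a dominant
map to a Shimura variety, and $\Gamma$ is arithmetic.

\begin{proof}
The common kernel of $A$ on $V_\C$ is $\C\varepsilon$. Hence every non-zero
$\fr g$-submodule contains $\varepsilon$, and so $V_\C$ is irreducible. If
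$\fr g\cap\fr w\ne A$, then $G$ contains the transvection $\exp E$, by Lemma \ref{comm}. A
connected irreducible subgroup of $\Sp(V)$ containing a transvection is all of $\Sp(V)$
(\cite{Katz}, Theorem 1.5).

If $\fr g\cap\fr w=A$, then the limit mixed Hodge structure shows that $\fr g$ has Hodge
types $(-1,1),(0,0),(1,-1)$, with $\dim\fr g^{-1,1}=r$. The orbit of $G(\R)$ is therefore
Hermitian symmetric of dimension $r$. The map from $S$ to a neat arithmetic quotient of this
orbit is algebraic \cite{Borel} and dominant, and so its image on fundamental groups has
finite index.
\end{proof}
\end{lem}

We shall use the following form of the criterion of Singh and Venkataramana \cite{SV}
(see \cite{BDN}, Lemma 1, or \cite{MSM}, Proposition 4.1): \emph{a Zariski dense subgroup of
$\Sp(V_\Z)$ has finite index if it contains two transvections whose directions are linearly
independent and orthogonal.}

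\begin{prop}\label{extra}
Either $\Gamma$ has finite index in $\Sp(V_\Z)$, or
\begin{equation}\label{star}
\Gamma\cap\exp\fr w\subset\exp A .
\end{equation}

\begin{proof}
The group $\Gamma\cap\exp\fr w$ is a lattice in its Zariski closure. If (\ref{star}) fails,
the two lemmas show that $G=\Sp(V)$, and that $\exp E'\in\Gamma$ for some non-zero multiple
$E'$ of $E$. Choose $u\in\Gamma\varepsilon$ with $Q(u,\varepsilon)\ne0$, and let
$N=\sum N_i$. For integers $a,b$, put $u'=\exp(aN+bE')u\in\Gamma\varepsilon$. Then
$$Q(u,u')=a\,Q(u,Nu)+\tfrac16a^3\,Q(u,N^3u)+b\,Q(u,E'u).$$
Since $Q(u,E'u)\ne0$, for sufficiently divisible $a\neq0$ there is an integer $b$ which
makes this vanish. If $u'$ were proportional to $u$, then $aN+bE'$ would kill $u$, whereas
$(aN+bE')^3u=a^3f(N)Eu\ne0$. As $\Gamma$ contains transvections in the directions $u$ and
$u'$, the criterion applies.
\end{proof}
\end{prop}

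\section{Polyhedral coverings of the index cone}

In this section, $f$ is any cubic form on a rational vector space $A$ of dimension $r\ge2$,
with a lattice $A_\Z$. The \emph{index cone} is the set of $y\in A_\R$ where $f(y)>0$ and
$M_y$ has signature $(1,r-1)$. Let $C$ be one of its connected components. It is also a
component of the set where $fH\neq0$.

\begin{lem}\label{convex}
The cone $C$ is convex, $\Cb$ contains no line, and $f(u,v,w)\ge0$ for $u,v,w\in\Cb$. If
$p\in\Cb$ and $f(p)>0$, then $f(p,p,e)>0$ for all non-zero $e\in\Cb$.

\begin{proof}
By the reverse Cauchy--Schwarz inequality, $f^{1/3}$ is concave along segments in $C$. Fix
$x\in C$. The set of $z\in C$ with $[x,z]\subset C$ is open; let $z\in C$ be a limit of such
points. Then $f^{1/3}$ is concave and positive on $[x,z]$. For $w$ inside this segment,
comparison with the tangent at $w$ gives $f(w,w,x)>0$ and $f(w,w,z)>0$. Suppose that
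$0\ne K\in\ker M_w$. Then $M_x(w,K)=0$ and $M_x(w,w)>0$, so that $M_x(K,K)<0$. Similarly
$M_z(K,K)<0$, contradicting $M_w(K,K)=0$. Thus $[x,z]\subset C$, and $C$ is convex.

We now have $M_x(w,w)>0$ for all $x,w\in C$. So $C$ lies in one half of the positive cone of
the Lorentzian form $M_x$, which gives the next two claims. Suppose finally that
$f(p,p,e)=0$. The form $M_p$ is negative semi-definite on $p^\perp$, and $M_p(e,e)\ge0$, so
$e\in\ker M_p$. For $x\in C$ we then have $M_x(p,e)=0$, $M_x(p,p)>0$ and $M_x(e,e)\ge0$.
Hence $e=0$.
\end{proof}
\end{lem}

Let $\Lambda\subset{\rm GL}(A_\Z)$ be a group preserving $f$ and $C$. It also preserves $H$.

\begin{lem}\label{finite}
Let $e_1,\ldots,e_r\in A_\Z\cap\Cb$ be linearly independent. Suppose that
$y_n=\sum_j a_{jn}\lambda_ne_j$ converges to $p$, where $a_{jn}\ge0$ and
$\lambda_n\in\Lambda$.

{\rm(i)} If $f(p)>0$, then the $\lambda_n$ take only finitely many values.

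{\rm(ii)} If $P(p)\ne0$ for some $\Lambda$-invariant homogeneous polynomial $P$ of positive
degree, then $p-\delta\lambda e_j\in\Cb$ for some $\delta>0$, some $\lambda\in\Lambda$ and
some $j$.

\begin{proof}
As $\Cb$ contains no line, the vectors $a_{jn}\lambda_ne_j$ are bounded. The $\lambda_ne_j$
are non-zero lattice vectors, so the $a_{jn}$ are bounded, and hence so are the vectors
$w_n=\sum_j a_{jn}e_j$. In case (i), the numbers
$f(y_n,y_n,\lambda_ne_j)=f(w_n,w_n,e_j)$ are bounded. By the last part of Lemma
\ref{convex}, so are all the $\lambda_ne_j$. In case (ii), $P(w_n)\to P(p)\ne0$, so along a
subsequence some $a_{jn}$ exceeds a fixed $\delta>0$. Then $\lambda_ne_j$ is bounded, and we
may take it to be constant.
\end{proof}
\end{lem}

By a \emph{polyhedral covering} of $C$, we mean a $\Lambda$-invariant collection of cones in
$\Cb$, each generated by $r$ independent lattice vectors, which is finite modulo $\Lambda$
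and whose union contains $C$. The primitive generators of these cones will be called
\emph{vertices}. The definition is unaffected by passing to a subgroup of finite index in
$\Lambda$. To classify such coverings, we first need a consequence of Cartan's theorem on
isoparametric cubics.

\begin{lem}\label{cartan}
Suppose that $r\geq 3$ and that $H$ is a constant multiple of a power of $f$. Then either
$r=3$ and $f$ is a product of three real linear forms, or $r\in\{6,9,15,27\}$ and $(f,C)$ is
isomorphic over $\R$ to the determinant and the positive cone of the $3\times3$ Hermitian
matrices over $\R,\C,{\bf H}$ or ${\bf O}$.

\begin{proof}
Put $n=r-1$. In coordinates adapted to a point of $C$, we have $f=x^3-3x|z|^2+c(z,z,z)$,
with $z\in\R^n$. Let $c_z$ be the symmetric matrix $c(z,\cdot,\cdot)$. On $x=1$ the
hypothesis reads
$$\log\det(I-c_z+zz^t)=\tfrac r3\log\big(1-3|z|^2+c(z,z,z)\big).$$
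With $\kappa=2(n+2)$, the terms of degree at most three give
$${\rm tr}\,c_z=0,\qquad {\rm tr}\,c_z^2=\kappa|z|^2,\qquad
{\rm tr}\,c_z^3=(2-n)\,c(z,z,z).$$
Let $B_{ijkl}=\sum_mc_{ijm}c_{klm}-4\delta_{ij}\delta_{kl}$. Polarizing these identities, we
find that
$$\sum B_{ijkl}^2=n(\kappa^2+16n),\qquad
\sum B_{ijkl}B_{ikjl}=n\big((2-n)\kappa-8\kappa+16\big).$$
The first expression plus twice the second is zero. This says that
$B_{ijkl}+B_{ikjl}+B_{iljk}$ has norm zero, so that $|c(z,z,\cdot)|^2=4|z|^4$. Thus $u=c/2$
is a harmonic cubic with $|\nabla u|^2=9|z|^4$. By Cartan \cite{Cartan}, such a cubic exists
only for $n=2,5,8,14,26$, and is unique up to orthogonal transformations. The forms listed
do satisfy the hypothesis, by homogeneity of their cones, and the lemma follows.
\end{proof}
\end{lem}

\begin{prop}\label{class}
If $C$ has a polyhedral covering, then one of the following holds.
\begin{enumerate}
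\item[(a)] $r=2$, and $f$ has a rational linear factor.
\item[(b)] $r=3$, and $f$ is a product of three real linear forms.
\item[(c)] $r\ge4$, and $f=x\,q(z_1,\ldots,z_{r-1})$ in rational coordinates, where $q$ is
Lorentzian and $C$ is the product of $\{x>0\}$ with one half of $\{q>0\}$.
\item[(d)] $r\in\{6,9,15,27\}$, and $f$ is a determinant as in Lemma \ref{cartan}.
\end{enumerate}

\begin{proof}
\emph{Step 1. If $p\in\partial C$ has $f(p)=0$ and $H(p)\ne0$, then $p$ is proportional to a
vertex.} Lemma \ref{finite}(ii), with $P=H$, gives $p=\delta e+p'$, where $e$ is a vertex
and $p'\in\Cb$. All terms in the expansion of $f(p)$ are non-negative, so they vanish. Hence
$p$ and $e$ span an isotropic subspace for the Lorentzian form $M_p$, and so are
proportional.

\emph{Step 2. Boundary points with $f>0$.} Near such a point, $\Cb$ is a finite union of
polyhedral cones, by Lemma \ref{finite}(i). So there is a point $p$ with $f(p)>0$, near
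which $\partial C$ coincides with a hyperplane $Y$. Necessarily $H(p)=0$; choose
$0\ne K\in\ker M_p$. For $u\in\Cb$ near $p$, we have $M_u(p,K)=0$ and $M_u(p,p)>0$.
Therefore $M_u(K,K)\le0$, with equality only if $K\in\ker M_u$. Applying this to $u\in Y$
and to $2p-u$ shows that $f(Y,K,\cdot)=0$. Applying it to $u\in C$ shows that $K\notin Y$,
and that $f(K)<0$ if $K$ points into $C$. Thus, for $u\in Y$,
$$f(u+sK)=f(u)+s^3f(K),\qquad M_{u+sK}=M_u|_Y\oplus\big(sf(K)\big).$$
For $u$ near $p$, it follows that $H(u+sK)\ne0$ for all $s>0$. So this half-line stays in
$C$ until it reaches a point of the kind considered in Step 1.

If $r\ge3$, this produces uncountably many rays through vertices, which is absurd. Hence $f$
vanishes on $\partial C$. If $r=2$, we conclude that $f$ vanishes on at least one boundary
ray. This ray is rational, by Step 1 if $H\ne0$ there, and because it is a multiple root
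otherwise. This is case (a), and we now take $r\ge3$.

\emph{Step 3. Let $g$ be an irreducible real factor of $f$ which vanishes on a non-empty
open subset $B\subset\partial C$. Then either $g$ divides every invariant homogeneous
polynomial $P$ of positive degree, or $\partial_eg\equiv0$ for some vertex $e$.} Indeed, if
$p\in B$ and $P(p)\ne0$, then $p\pm\delta e\in\Cb$ for some vertex $e$ and some $\delta>0$,
by Lemma \ref{finite}(ii). The segment joining these points lies in $\partial C$, so
$\partial_eg(p)=0$. By Baire's theorem, either $P$ or one of the $\partial_eg$ vanishes on
an open subset of $B$, and so is divisible by $g$.

\emph{Step 4.} Since $H\not\equiv0$, no derivative $\partial_ef$ vanishes identically. If
$f$ is absolutely irreducible, repeated use of Step 3 therefore shows that $H$ is a constant
multiple of a power of $f$, and Lemma \ref{cartan} applies.

Suppose that $f=xq$, with $x$ a rational linear form, positive on $C$. Passing to a subgroup
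of finite index, we may assume that $x$ is invariant. As $\Cb$ contains no line, some factor
$g$ of $q$, not proportional to $x$, vanishes on an open subset of $\partial C$. Step 3 with
$P=x$ shows that $q$ is degenerate (if $g$ is linear, this is automatic). Since
$H\not\equiv0$, the radical of $q$ is a line on which $x\ne0$. The condition on the
signature then gives (b) or (c).

Otherwise $f$ is a product of three conjugate linear forms, and $r=3$. These forms are all
real, since $\partial C$ cannot lie in the union of a plane and a line.
\end{proof}
\end{prop}

In case (c), we shall say that a vector has \emph{rank one} if it spans the $x$-axis. In
case (d), we use the rank of a Hermitian matrix. In both cases a vector $N$ of rank one
satisfies $f(N,N,\cdot)=0$, and one of $\pm N$ lies in $\Cb$.

\begin{lem}\label{vertex}
In cases {\rm(c)} and {\rm(d)}, the group $\Lambda$ has finite index in the group $\Lambda'$
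of all automorphisms of $(A_\Z,f,C)$. There is a vertex of rank one, unless $r=9$ and $f$ is
a determinant with no non-trivial rational zero.

\begin{proof}
Fix $u\in C\cap A$, and representatives $\sigma_i$ for the cones of the covering. If
$\lambda'\in\Lambda'$, then $u\in\lambda'^{-1}\lambda\sigma_i$ for some $i$ and some
$\lambda\in\Lambda$. Lemma \ref{finite}(i), applied to $\Lambda'$, leaves finitely many
possibilities for $\lambda'^{-1}\lambda$. This proves the first claim.

We next find a rational vector of rank one; only case (d) needs comment. For $r=15,27$,
there is a rational zero of $f$, as for any cubic form in at least 14 variables \cite{HB}.
For $r=6$, the singular locus of $f$ is a Severi--Brauer surface with a zero-cycle of degree
4, and so has a rational point. Take $u$ as the identity matrix. The trace form is minus the
Hessian of $\log f$ at $u$, so it and the adjugate map are defined over $\Q$. Either a
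rational zero of $f$ or its adjugate has rank one.

Let then $N\in\Cb$ be rational of rank one. The rational linear form $\xi=f(N,u,\cdot)$ is
non-negative on $\Cb$, and vanishes there only on the ray of $N$. Suppose that no vertex
lies on this ray, so that $\xi$ has a positive lower bound on the vertices. Write $u+sN$ in
terms of the vertices of a cone containing it. Since $\xi(u+sN)=\xi(u)$, the coefficients
are bounded as $s\to\infty$. As there are finitely many cones modulo $\Lambda$, so is
$f(u+sN)$. But $f(u+sN)=f(u)+3s\,\xi(u)$ is unbounded.
\end{proof}
\end{lem}

\section{Arithmeticity of the monodromy group}

We return to the variation of Section 1, with $r\ge2$. Let $C$ be the component of the index
cone containing the interior of the given monodromy cone, and let
$A_\Z=\{N\in A:\exp N\in\Gamma\}$. Let $\Gamma_C$ be the stabilizer of $C$ in $\Gamma$,
acting by conjugation, and $\Lambda$ its image in ${\rm GL}(A_\Z)$. Any element of $\Gamma$
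which normalizes $A$ preserves $W$, hence fixes $E$, and hence preserves $f$.

\begin{prop}\label{cover}
If {\rm(\ref{star})} holds, then the monodromy cones which span $A_\R$, and whose interiors
meet $C$, form a polyhedral covering of $C$.

\begin{proof}
The weight filtration is $W$ throughout the interior of such a cone, so this interior lies
in $C$. An element of $\Gamma$ carrying one such cone to another therefore lies in
$\Gamma_C$. Thus the collection is finite modulo $\Lambda$, and it is locally finite in $C$
by Lemma \ref{finite}(i).

Suppose that its union does not contain $C$. A general segment in $C$, leading out of the
union, leaves it transversally through an interior point $y$ of a codimension one face of
one of the cones. Let this cone have generators $N_1,\ldots,N_r$, the face being spanned by
the first $r-1$. Let $\alpha$ be a linear form on $A$ which vanishes on the face, with
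$\alpha(N_r)>0$. It suffices to find a cone of the collection with the same face, lying in
$\alpha\le0$.

The face corresponds to a smooth compact curve $Y$, a component of the intersection of $r-1$
components of $D$. Let $Y^\circ$ be the complement in $Y$ of the other components. The
monodromy of a punctured tubular neighbourhood of $Y^\circ$ commutes with
$N_1,\ldots,N_{r-1}$, hence with $y$, and so preserves $W$. It acts by $\pm1$ on
${\rm Gr}^W_6$. On ${\rm Gr}^W_4$ it preserves a lattice, the Lorentzian form $M_y$, and the
positive line spanned by $y$. So it acts on ${\rm Gr}^W$ through a finite group, and
trivially by neatness. By (\ref{star}), it lies in $\exp A$.

Composing its logarithm with $\alpha$ now gives a homomorphism $\pi_1(Y^\circ)\to\Q$. On the
loop about a puncture, this takes the value $\alpha(N')$, where $N'$ is the logarithm for
the remaining branch of $D$ there. These values sum to zero, and one of them is
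$\alpha(N_r)>0$. So another is negative, and $N_1,\ldots,N_{r-1},N'$ generate the required
cone.
\end{proof}
\end{prop}

It remains to treat cases (c) and (d) of Proposition \ref{class}. Until Theorem \ref{main},
we assume that (\ref{star}) holds, that we are in one of these cases, and that $N$ is a
vertex of rank one.

There is a real grading of $V$ which splits $W$, is compatible with $Q$, and for which $A$
is homogeneous (\cite{CKS}, (2.20)). It identifies $V_\R$ with the Freudenthal module
$\R\oplus A_\R\oplus A_\R^*\oplus\R$ of the Jordan algebra with norm $f$. We recall the
structure of this module (see \cite{Gross, LM}). The group $\Aut(f)$ acts on it, preserving
the grading and fixing $E$. The algebra $\fr{aut}(f)\oplus A_\R$ lies in a semisimple
algebra $\fr f\subset\fr{sp}(V_\R)$, in which $A_\R$ is the nilradical of a parabolic
subalgebra. We have
$$\fr{sp}(V_\R)=\fr f\oplus\fr m,$$
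where $\fr m$ is the irreducible $\fr f$-module with highest weight vector $E$.

In case (c), $N$ lies in the factor $\fr{sl}_2$ of $\fr f$, and in case (d) it is a long
root vector. We have $N^2=0$. Put $L=V/\ker N$ and $L'=\ker N/\im N$; the form
$Q(\cdot,N\cdot)$ on $L$ has signature $(2,k)$, up to sign. Let $\fr n\subset\fr{sp}(V_\R)$
be the nilradical of the stabilizer of $\im N$. It centralizes $N$, it contains
$\fr n_2=\Sym^2(\im N)_\R$, and $\fr n/\fr n_2=\Hom(L,L')_\R$. The centralizer of $N$ in
$\fr f$ is $\fr l\oplus\fr h$, where $\fr l$ centralizes an $\fr{sl}_2$-triple through $N$,
and $\fr h=\fr f\cap\fr n$. The latter is a Heisenberg algebra of dimension $2m+1$,
contained in $\fr{aut}(f)\oplus A_\R$, with $\fr h\cap\fr n_2=\R N$. We write $\fr h_1$ for
its image in $\Hom(L,L')_\R$. The possibilities are as follows.
$$
\begin{array}{c|c|c|c|c}
 & \fr f & \fr l & k & m\\ \hline
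\text{(c)} & \fr{sl}_2\oplus\fr{so}(2,r-1) & \fr{so}(2,r-1) & r-1 & 0\\
\text{(d)},\ r=6 & \fr{sp}(6,\R) & \fr{so}(2,3) & 3 & 2\\
\text{(d)},\ r=9 & \fr{su}(3,3) & \fr{so}(2,4)\oplus\fr u(1) & 4 & 4\\
\text{(d)},\ r=15 & \fr{so}^*(12) & \fr{so}(2,6)\oplus\fr{su}(2) & 6 & 8\\
\text{(d)},\ r=27 & \fr e_{7(-25)} & \fr{so}(2,10) & 10 & 16
\end{array}
$$
In all cases $k\ge3$ and $k+m=r-1$. The vectors of an irreducible module which are killed by
the nilradical of a parabolic subalgebra form its extreme graded piece. Hence the
centralizer of $A$ in $\fr m$ is $\R E$, and the centralizer of $\fr h$ in $\fr m$ lies in
$\fr n_2$.

\begin{lem}\label{group}
Let $\Gamma_N$ be the centralizer of $N$ in $\Gamma$.

{\rm(i)} The group $\Gamma\cap\exp\fr n$ is a lattice in $\exp\fr h$.

{\rm(ii)} The Zariski closure of $\Gamma_N$ has Lie algebra contained in
$\fr l+\fr h+\fr n_2$.

{\rm(iii)} An element of $\Gamma_N$ which acts trivially on $L$ lies in $\exp\fr h$.

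\begin{proof}
We first show that $\Gamma$ contains a lattice in $\exp\fr h$. This is clear in case (c). By
Lemma \ref{comm}, $\Gamma_C$ lies in $(\Aut(f)\ltimes\exp A_\R)\times\exp\R E$. By
(\ref{star}), its projection to the last factor factors through $\Lambda$. In case (d),
Lemma \ref{vertex} shows that $\Lambda$ is an arithmetic lattice in the simple group
$\Aut(f)$, which has real rank two. It therefore has property (T), and the projection is
trivial. Thus $\Gamma_C$, an extension of $\Lambda$ by $A_\Z$, is an arithmetic subgroup of
a rational group with Lie algebra $\fr{aut}(f)\oplus A_\R$. The intersection $\fr h$ of this
algebra with $\fr n$ is rational, and the claim follows.

The Zariski closure of $\Gamma\cap\exp\fr n$ has Lie algebra $\fr u$, with
$\fr h\subset\fr u\subset\fr n=\fr h\oplus(\fr m\cap\fr n)$. The space $\fr u\cap\fr m$ is
stable under $A$, so if non-zero it contains $E$, contrary to (\ref{star}). This proves (i).

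An element $x$ of the Lie algebra in (ii) centralizes $N$, and normalizes $\fr h$ by (i).
Its component in $\fr f$ therefore lies in $\fr l\oplus\fr h$. Its component $x'\in\fr m$
satisfies $[x',\fr h]\subset\fr h\cap\fr m=0$, and so lies in $\fr n_2$. This proves (ii).
By (ii) and the table, the elements in (iii) act on $L'$ through a compact group. They
preserve a lattice, so act trivially by neatness, and (i) applies.
\end{proof}
\end{lem}

The points of $D$ at which the local logarithms span a line form an open subset of $D$. Let
$Z$ be its connected component containing the general point of a divisor whose logarithm is
a multiple of $N$. Let $D_j$ run over the components of $D$ which meet $Z$, and put
$Z_j=Z\cap D_j$. Near $Z$, we regard $N$ as a single-valued flat endomorphism, namely the
smallest element of the ray of local logarithms whose exponential lies in $\Gamma$. The
logarithm about $D_j$ is $m_jN$, for a positive integer $m_j$, and the monodromy near $Z$
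lies in $\Gamma_N$. We set
$$\calL={\mathcal O}\big(\textstyle\sum m_jD_j\big),$$
and denote by $\lambda$ the canonical extension of the Hodge bundle $F^3$.

The local system $V/\im N$ extends across $Z$, and over $Z$ it is an extension of polarized
variations $L$ and $L'$, of weights 4 and 3. Since $NF^3\ne0$ at a large complex structure
limit point, $L$ has Hodge numbers $h^{3,1}=h^{1,3}=1$ and $h^{2,2}=k$. Its period map is a
map $\pi:Z\to X$, where $X$ is a neat arithmetic quotient of the $k$-dimensional domain of
type IV. The bundle $\lambda|_Z$ is the pullback of the ample Hodge bundle on $X$.

The map $\pi$ is proper. By \cite{Grif}, Section 9, it suffices to check that the logarithm
$N'$ about a component of $D_j\setminus Z_j$ acts non-trivially on $L$. If not, then
$N'\in\fr h$ by Lemma \ref{group}(iii). Then $N+N'$ has the same weight filtration as $N$,
so $N'\in\fr h\cap\fr n_2=\R N$, contrary to the definition of $Z$.

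\begin{lem}\label{degree}
Let $Y$ be a smooth compact curve mapping to $Z$. If the monodromy along $Y$ fixes a real
splitting of $V/\im N\to L$, then $\calL$ has degree zero on $Y$.

\begin{proof}
The stabilizer of $N$ and the splitting in $\Sp(V_\R)$ is
$({\rm O}(L)\times\Sp(L'))\ltimes\exp\fr n_2$. The trace on $\fr n_2\cong\Sym^2L_\R$ gives a
homomorphism $\chi$ from this group to $\R$, with $\chi(\exp N)=1$. Perturb the map from $Y$
to a nearby $C^\infty$ map into $\overline S$ which meets $D$ transversally, at smooth
points. This does not change the pullback of $V/\im N$. So $\chi$ defines a homomorphism on
the fundamental group of $Y$ punctured at these points. Its values $\pm m_j$ on the loops
about the punctures sum to zero, and this sum is the degree of $\calL$.
\end{proof}
\end{lem}

Consider now a connected component of a fibre of $\pi$. It is compact, and its monodromy is
trivial on $L$, so lies in $\exp\fr h$. By the theorem of the fixed part, the Hodge
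structure on $L'$ is constant along it. The class of the extension $V/\im N$ then defines a
holomorphic map $\nu$ from it to the quotient of
$$\Hom(L,L')_\C/F^0\cong\Hom(L,L')_\R$$
by a lattice in $\fr h_1$. The projection of $\nu$ to $\Hom(L,L')_\R/\fr h_1$ is
pluriharmonic, and hence constant. Thus $\nu$ takes values in a real torus of dimension
$2m$.

We call the connected components of the fibres of these maps $\nu$ \emph{level sets}. We say
that $Z_j$ is \emph{large} if some non-empty open subset of it meets every level set in a
discrete set. Since $\dim Z_j=k+m$, there is then an open subset of $Z_j$ on which $\pi$ is
a submersion, and on which $\nu$ is a local diffeomorphism from each fibre to its torus.

\begin{lem}\label{level}
Every level set $\Phi$ meets a large $Z_j$. The bundles $\lambda$ and $\calL$ are
numerically trivial on $\Phi$.

\begin{proof}
The lifts of $\nu$ are constant along $\Phi$, so the monodromy near $\Phi$ lies in
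$\exp\Z N$. The second claim follows from Lemma \ref{degree}. The limit filtrations along
$\Phi$ agree on $V/\im N$, and so lie in one orbit of $\exp\fr n_{2,\C}$. Modulo $\exp\C N$
they define a holomorphic map from $\Phi$ to an affine space, which must be constant.

Let $\Omega$ denote a generator of $F^3$, and choose a linear form $\xi$ on $V_\C$ which is
non-zero on the limit of $NF^3$ along $\Phi$. The function
$\tau(F)=\xi(\Omega)/\xi(N\Omega)$ satisfies $\tau(e^{cN}F)=\tau(F)+c$. Hence
$$\Theta=(t,F')=\big(e^{2\pi i\tau(F)},\ e^{-\tau(F)N}F\big)$$
is a single-valued holomorphic map on a connected neighbourhood $U$ of $\Phi$ in
$\overline S$. Locally $t$ is a unit times $\prod z_j^{m_j}$, so it vanishes exactly on
$U\cap D$. We choose $U$ to meet only those components of $D$ which meet $\Phi$.

The map $\Theta$ generically has rank $r$, since it locally determines the period map. It is
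locally constant on level sets, and $\Phi$ is a compact connected component of one of its
fibres. After shrinking $U$, it is therefore a proper map onto an $r$-dimensional analytic
subset of an open set. The locus $t=0$ in this image has dimension $r-1$. So $\Theta$ has
rank $r-1$ somewhere on one of the $Z_j$, which is then large.
\end{proof}
\end{lem}

\begin{lem}\label{vanish}
If $Z_j$ is large, then $\lambda^{-a}\otimes\calL^{b}$ has no non-zero holomorphic section
on $Z_j$, for any integers $a>0$ and $b$.

\begin{proof}
Work in the open subset of $Z_j$ described before Lemma \ref{level}. There $\fr h_1$ is the
image of the derivative of $\nu$ along a fibre of $\pi$. It is therefore a complex subspace
of $\Hom(L,L')_\C/F^0$, and by Griffiths transversality it lies in $F^{-1}/F^0$. This says
that it is a Hodge substructure of type $(-1,0),(0,-1)$. It is rational and monodromy
invariant by Lemma \ref{group}(i), so by analytic continuation it is a subvariation over all
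of $Z_j$. Let $\fr h_1^\perp$ be its orthogonal complement. Projecting the extension class
gives a holomorphic section $\nu_1$, over $Z_j$, of the family of $m$-dimensional complex
tori associated with $\fr h_1$.

The points $z$ at which $\nu_1$ is torsion are dense in our open set. If $n\nu_1(z)=0$, then
the closed analytic subset $T=\{n\nu_1=0\}$ of $Z_j$ is locally isomorphic to $X$ at $z$.
The Baily--Borel boundary of $X$ has dimension at most one, and $k\ge3$, so there is a
complete curve in $X$ through $\pi(z)$. As $\pi$ is proper, there is a complete curve
$Y\subset T$ through $z$ lying over it.

The splittings of $V/\im N\to L$ form an affine space under $\fr h_1\oplus\fr h_1^\perp$.
Since $\nu_1$ is torsion on $Y$, the monodromy along $Y$ fixes a point of this space modulo
$\fr h_1^\perp$. By Lemma \ref{group}(ii), a subgroup of finite index fixes a point modulo
$\fr h_1$. So Lemma \ref{degree} applies to a finite cover of $Y$, and $\calL$ has degree
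zero on $Y$. As $\lambda$ has positive degree, any section vanishes on $Y$, and in
particular at $z$. It therefore vanishes identically.
\end{proof}
\end{lem}

We can now prove the result announced in the Introduction.

\begin{thm}\label{main}
Consider a family of Calabi--Yau threefolds with $h^{2,1}=r\ge2$, or any polarized integral
variation of weight three and type $(1,r,r,1)$, over a smooth connected quasi-projective
base of dimension $r$. Suppose that it has a large complex structure limit point, with cubic
form $f$. Exclude the following three cases:
\begin{itemize}
\item $r=2$, and $f$ has a rational linear factor;
\item $r=3$, and $f$ is a product of three real linear forms;
\item $r=9$, and $f$ is equivalent over $\R$ to the determinant of complex Hermitian
$3\times3$ matrices, and has no non-trivial rational zero.
\end{itemize}
Then the monodromy group $\Gamma$ is arithmetic. Either it has finite index in $\Sp(V_\Z)$,
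or the period map is a dominant map to a Shimura variety. The latter can happen only if $f$
is as in Proposition \ref{class}{\rm(c)} or {\rm(d)}.

\begin{proof}
Suppose that $\Gamma$ has infinite index in $\Sp(V_\Z)$. By Propositions \ref{extra},
\ref{cover} and \ref{class}, condition (\ref{star}) holds and we are in case (c) or (d). By
Lemma \ref{vertex}, there is a vertex $N$ of rank one, so the preceding lemmas apply. In
view of Lemma \ref{dich}, it is enough to show that $G\ne\Sp(V)$.

The expression
$$\psi=Q(\Omega,N\Omega)$$
is unchanged when $\Omega$ is replaced by $e^{cN}\Omega$. It therefore defines a holomorphic
section of $\lambda^{-2}$ near $Z$. Assume that $G=\Sp(V)$. The Zariski closure in
$\P(V_\C)$ of the lines $F^3$ is $G$-invariant, and so is the whole space. Hence $\psi$ is
not identically zero, and has a finite order $n_j\ge0$ along each $Z_j$.

Write $\min_j n_j/m_j=b/a$, with $a>0$. Then $\psi^a$ is a holomorphic section of
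$\lambda^{-2a}\otimes\calL^{-b}$ near $Z$, and as such it is non-zero at some point of $Z$.
Let $\Phi$ be the level set through this point. It is a connected projective variety on
which this bundle is numerically trivial, so the section vanishes nowhere on $\Phi$. By
Lemma \ref{level}, it is then non-zero on some large $Z_j$. This contradicts Lemma
\ref{vanish}.
\end{proof}
\end{thm}

\begin{example}
The mirror of the resolved hypersurface of degree 24 in $\P(1,1,2,8,12)$ has $r=3$. It has a
large complex structure limit point whose cubic form is proportional to
$$y_1\,(4y_1^2+3y_1y_2+6y_1y_3+3y_2y_3+3y_3^2);$$
see \cite{HLY}, or Section 3 of \cite{TW}. The conic is smooth, and so the monodromy group
has finite index in $\Sp(8,\Z)$. No monodromy matrix need be computed to reach this
conclusion.
\end{example}

\end{document}
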